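\documentclass[reqno,11pt]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\e{\varepsilon}
\def\G{\mathcal G}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Maximal collapse rate for supercritical NLS]{Maximal collapse rate for the mass-supercritical NLS without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how fast an $H^1(\R^d)$ solution of the focusing nonlinear Schr\"odinger equation can collapse when $d\geq2$ and the critical index satisfies $0<s_c<1$, $s_c\neq\frac12$. With no symmetry or decay assumption, we prove that the time-averaged blow-up exponent of the gradient is at most $1/(2-2s_c)$ if $s_c<\frac12$, and at most $1/(2-s_c)$ if $s_c>\frac12$. Both values are attained, the second one for $d\geq3$, by solutions concentrating on a shrinking circle or two-sphere. They generally exceed the optimal radial exponent of Merle, Rapha\"el and Szeftel. The proofs use virial estimates with cylindrical weights adapted to the solution, and an energy method for cylindrically symmetric functions.
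\end{abstract}

\maketitle

\section{Introduction}

Wave collapse occurs in nonlinear optics, in plasmas and in Bose-Einstein condensates with attractive interactions, see e.g. \cite{SS}. Its basic model is the focusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\left\{\begin{aligned}
i\partial_tu+\Delta u&=-|u|^{p-1}u,\quad (t,x)\in\R\times\R^d\\
u(0)&=u_0\in H^1(\R^d)
\end{aligned}\right..
\end{equation}
We always assume that
\[
d\geq2,\qquad 0<s_c:=\frac d2-\frac2{p-1}<1 .
\]
The problem is locally well-posed, see \cite{Caz}, and the flow preserves
\[
M=\int|u|^2\,dx,\qquad E=\frac12K-\frac1{p+1}\int|u|^{p+1}\,dx,\qquad\hbox{where}\quad K=K(t):=\int|\nabla u(t)|^2\,dx .
\]

Negative energy forces blow-up in finite time for data with finite variance (Glassey \cite{Gla}) and, if $p\le5$, for radial data (Ogawa and Tsutsumi \cite{OT}). Martel \cite{Mar} and Bellazzini and Forcella \cite{BF} treated cylindrically symmetric data. In \cite{BF} the virial weight is a sum of functions of fewer variables, and the remainders are absorbed by a negative multiple of $K$ contained in the main term. Very recently Yang \cite{Y} and Liu and Yang \cite{LY} removed all symmetry and decay assumptions for $s_c\leq\frac12$, by means of one-dimensional weights which depend on the solution.

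This paper concerns the \emph{speed} of the collapse. If $u$ blows up at time $T<\infty$, the local theory gives $\|\nabla u(t)\|_{L^2}\gtrsim(T-t)^{-(1-s_c)/2}$. In the other direction, for data with finite variance the virial identity gives $\int_0^T(T-t)K\,dt<\infty$, see \cite{MRS}. For an integer $k>2s_c$ let
\[
\alpha_k:=1-\frac{2s_c}{k}.
\]
Merle, Rapha\"el and Szeftel \cite{MRS} proved that, for $p<5$, \emph{radial} solutions satisfy
\begin{equation}\label{rate}
\int_t^T(T-\tau)\|\nabla u(\tau)\|_{L^2}^2\,d\tau\leq C(T-t)^{\frac{2\alpha}{1+\alpha}}
\end{equation}
with $\alpha=\alpha_{d-1}=\frac{5-p}{(p-1)(d-1)}$. This is an averaged form of $\|\nabla u(t)\|_{L^2}\lesssim(T-t)^{-1/(1+\alpha)}$. They also showed that the bound is attained, by constructing the collapsing rings predicted in \cite{FGW}; see also \cite{HPR}. Their upper bound relies on the radial Sobolev inequality. To our knowledge, \eqref{rate} was not known for general solutions with any $\alpha>0$, even under a finite variance assumption.

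Our first result provides such a bound.

\begin{theorem}\label{thm:upper}
Assume one of the following:
\begin{itemize}
\item[(i)] $0<s_c<\frac12$ and $\alpha=\alpha_1=1-2s_c$;
\item[(ii)] $\frac12<s_c<1$ and $0<\alpha<\alpha_2=1-s_c$.
\end{itemize}
Then every solution $u\in C([0,T);H^1(\R^d))$ of \eqref{NLS} with $T<\infty$ satisfies \eqref{rate} for $t$ close to $T$, with $C$ depending only on $d,p,\alpha$ and $M$.
\end{theorem}

The second result shows that these exponents cannot be improved. We write $x=(\bar x,z)\in\R^{k+1}\times\R^{d-k-1}$.

\begin{theorem}\label{thm:example}
Let $k$ be an integer with $2s_c<k\leq d-1$. There are $T,c\in(0,\infty)$ and a solution $u=u(t,|\bar x|,|z|)\in C([0,T);H^1(\R^d))$ of \eqref{NLS} such that, as $t\to T$,
\[
(T-t)^{\frac1{1+\alpha_k}}\|\nabla u(t)\|_{L^2}\to c,\qquad |u(t)|^2\rightharpoonup M\delta_0 .
\]
\end{theorem}

This solution concentrates along a $k$-dimensional sphere of radius $\sim(T-t)^{\alpha_k/(1+\alpha_k)}$. The case $k=d-1$ is the one in \cite{MRS}. Taking $k=1$ or $k=2$, we obtain the maximal collapse rate.

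\begin{corollary}\label{cor}
For a solution blowing up at time $T<\infty$ let
\[
\nu(u):=\liminf_{t\to T}\frac{\log\|\nabla u(t)\|_{L^2}}{|\log(T-t)|}.
\]
The maximum of $\nu(u)$ over all such $H^1$ solutions is
\[
\frac1{2-2s_c}\quad\hbox{if } 0<s_c<\tfrac12,\ d\geq2,\qquad\qquad \frac1{2-s_c}\quad\hbox{if } \tfrac12<s_c<1,\ d\geq3 .
\]
\end{corollary}

\begin{remark}
For $d=2$ the upper bound of \cite{MRS} thus holds without symmetry in its whole range $3<p<5$. For $d=3$ and $3<p<5$ it holds up to an arbitrarily small loss in the exponent. It is \emph{false} for nonradial solutions if $d=3$ and $\frac73<p<3$, and for all $0<s_c<1$ if $d\geq4$.
\end{remark}

\begin{remark}
The maximal exponent depends only on $s_c$, and its limits at $s_c=\frac12$ are $1$ from the left and $\frac23$ from the right. The jump occurs where the soliton in the directions normal to a circle ceases to be mass-subcritical.
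\end{remark}

\begin{remark}
We do not determine the maximal exponent for $s_c=\frac12$, which includes the cubic equation in $\R^3$. There our arguments only place it in $[\frac23,1]$ when $d\ge3$. We also do not prove \eqref{rate} at the endpoint $\alpha=\alpha_2$, nor the optimality of case (ii) when $d=2$.
\end{remark}

The proofs are made of the following steps.
\begin{itemize}
\item As in \cite{BF}, we add up weights depending on one or two variables, and we absorb the remainders into the kinetic energy. To get \eqref{rate} we need a weight $\psi$ with $|\nabla\psi|\lesssim\ell$ which acts on all concentrations at scales below $\ell^{1/\alpha}$. For $s_c<\frac12$ the weights of \cite{Y,LY} do this, once their threshold is tied to $T-t$.
\item For $s_c>\frac12$ those weights do not control the potential energy, see \cite[Remark 3.3]{LY}. In this range, however, a virial identity in $d-1$ directions is already coercive. So it suffices to have, approximately, $\nabla^2\psi\geq-I$ everywhere and $-\Delta\psi\geq d-1$ where $u$ concentrates.
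\item Our building block is a cylindrical weight which solves a variational problem for a planar projection of the mass. Its optimality gives a sign to the term produced by its time dependence. This use of monotonicity appears, in one dimension, in \cite{Y}. The variational problem is suggested by weak optimal transport \cite{GJ} and by the Lasry-Lions regularization \cite{LL}.
\item The main new step is to superpose these blocks over many scales. At each point we choose the plane in which $I+\nabla^2\psi$ is still largest. At a concentration point the mass has dimension less than two on a positive proportion of the scales. This drives all eigenvalues of $I+\nabla^2\psi$ but one close to zero.
\item For Theorem \ref{thm:example} we adapt the scheme of \cite{MRS} to spheres of higher codimension. It consists of an approximate solution of high order, an energy-momentum estimate, and the compactness argument of \cite{Me,MM}.
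\end{itemize}

\subsection{Notation and structure of the paper}
We write $\|\cdot\|_q$ for the $L^q$ norm, $(f,g)=\Re\int f\bar g$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. Balls are denoted by $B(x,r)$, and $B_r=B(0,r)$. For a symmetric matrix $A$, $A_+$ is its positive part and $\lambda_2(A)$ is its second largest eigenvalue; both are Lipschitz functions of $A$. The symbols $\lesssim$, $\gtrsim$, $\sim$ denote bounds up to multiplicative constants.

The cylindrical weights are built in Section \ref{sec:weights}. In Section \ref{sec:low} we reduce Theorem \ref{thm:upper} to a virial estimate and prove case (i). Case (ii) is proved in Section \ref{sec:high}, and Theorem \ref{thm:example} in Section \ref{sec:example}. Appendix \ref{app} lists the facts we use about the Ground State.

\section{Localization properties of cylindrical weights}\label{sec:weights}

In this section $\gamma\in(0,\frac18)$ is fixed, $\sigma>0$ is small depending on $\gamma$ and $d$, and $\e:=\sigma^{\gamma/5}$. Let $g\in C_c^\infty(\R^2)$ be even, nonnegative, positive on $\overline{B_2}$ and of integral one. Set $g_\sigma=\sigma^{-2}g(\cdot/\sigma)$.

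\subsection{A variational problem in the plane}
For a bounded function $W\geq0$ on $\R^2$ put
\[
W^\sharp(z)=\sup_{z'}\Big(W(z')-\frac\e2|z-z'|^2\Big)\geq W(z),\qquad
\mathcal P(W)=\frac1\e\int W^\sharp+\frac{\sigma^2}2\int W^2 .
\]
Let $\mathcal C$ be the set of bounded $C^1$ functions $W\geq0$ with $\mathcal P(W)<\infty$ and $-I\leq\nabla^2W\leq\e I$ in the sense of distributions. The set $\mathcal C$ and the map $W\mapsto\int W^\sharp$ are convex.

\begin{lemma}\label{lem:plane}
Let $0\leq\mu\in L^1\cap L^2(\R^2)$ with $\|\mu\|_1\lesssim1$. The functional $\int W\mu-\mathcal P(W)$ has a unique maximizer $W_\mu\in\mathcal C$, and the following hold.
\begin{itemize}
\item[(i)] $W_\mu+|\nabla W_\mu|+\mathcal P(W_\mu)\lesssim\e$, and $W_\mu=0$ if $\mu\leq1/\e$.
\item[(ii)] $\|W_\mu-W_{\mu'}\|_2\leq\sigma^{-2}\|\mu-\mu'\|_2$, and $|\mathcal P(W_\mu)-\mathcal P(W_{\mu'})|\leq(\|\mu\|_2+\|\mu'\|_2)\|W_\mu-W_{\mu'}\|_2$.
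\item[(iii)] If $\mu\geq\e^{-4}$ on $B(z_0,\sigma)$, then $\Delta(W_\mu*g_\sigma)(z_0)\leq-c_0$, where $c_0>0$ depends only on $g$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $0\in\mathcal C$, we may restrict to those $W$ with $\mathcal P(W)\leq\int W\mu$. Let $h=\sup W$. The definition of $W^\sharp$ gives $\int W^\sharp\gtrsim h^2/\e$, while $\mathcal P(W)\lesssim h$. Hence $h+\mathcal P(W)\lesssim\e$. Moreover $W\geq0$ and $\nabla^2W\leq\e I$ imply $|\nabla W|^2\leq2\e W$. A maximizing sequence $W_n$ thus has a locally uniform limit $W$ along a subsequence, and $W^\sharp\leq\liminf W_n^\sharp$. By Fatou's lemma $W$ is a maximizer. It is unique by strict concavity. If $\mu\leq1/\e$ the functional is nonpositive, so $W_\mu=0$. This proves (i).

By strong concavity,
\[
\int(W_\mu-W_{\mu'})\mu\geq\mathcal P(W_\mu)-\mathcal P(W_{\mu'})+\frac{\sigma^2}2\|W_\mu-W_{\mu'}\|_2^2 .
\]
Together with the same inequality with $\mu$ and $\mu'$ exchanged, this gives (ii).

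For (iii) take $z_0=0$, write $W=W_\mu$, and let $l$ be the affine function tangent to $W$ at $0$. The function $f=\frac\e2|z|^2-W+l$ is convex and nonnegative, and $f(0)=0$. Hence $f\leq z\cdot\nabla f$, and the mean of $f$ on $\partial B_{2\sigma}$ is at most $\frac1{2\pi}\int_{B_{2\sigma}}\Delta f$. As $f$ is subharmonic,
\[
\sup_{B_\sigma}f\lesssim\int_{B_{2\sigma}}\Delta f\lesssim\sigma^2\big(2\e-\Delta(W*g_\sigma)(0)\big).
\]
Suppose that (iii) fails. If $c_0$ and $\e$ are small, we get $f\leq\sigma^2/4$ on $B_\sigma$. Put $q=l+\frac{\sigma^2}4-\frac12|z|^2$. Then
\[
q-W=f+\frac{\sigma^2}4-\frac{1+\e}2|z|^2
\]
is concave, with maximum $\sigma^2/4$ at the origin. It is at least $\sigma^2/8$ on $B_{\sigma/3}$. It is negative on $\partial B_\sigma$, hence outside $B_\sigma$.

Let $W_1=\max(W,q)$ and $F=\frac\e2|z|^2-W_1$. Define $\tilde W$ by requiring that $\frac\e2|z|^2-\tilde W$ be the convex envelope of $F$. We have $F(z+e)+F(z-e)-2F(z)\leq(1+\e)|e|^2$. The envelope inherits this inequality, as one sees by translating all points of a convex combination by $\pm e$. Therefore $-I\leq\nabla^2\tilde W\leq\e I$. Also $W_1\leq\tilde W\leq W+\sigma^2/4$, and $\tilde W^\sharp=W_1^\sharp$ because $F$ and its envelope have the same Legendre transform.

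If $W_1^\sharp(z)>W^\sharp(z)$, the supremum defining $W_1^\sharp(z)$ is attained at a point $z'\in B_\sigma$ where $q>W$. Then $z=z'-\e^{-1}\nabla q(z')$, so $z$ lies in a fixed disc of radius $2\sigma/\e$. It follows that $\tilde W\in\mathcal C$ and
\[
\mathcal P(\tilde W)-\mathcal P(W)\lesssim\frac{\sigma^2}\e\Big(\frac\sigma\e\Big)^2+\sigma^4\int\tilde W^\sharp\lesssim\sigma^4\e^{-3},
\qquad\int(\tilde W-W)\mu\gtrsim\sigma^4\e^{-4}.
\]
This contradicts the maximality of $W$.
\end{proof}

\subsection{Estimates for the weights in $\R^d$}
Let $\G(x)=e^{-\langle x\rangle}$; all its derivatives are $O(\G)$. Let $\chi\in C_c^\infty(B_2)$ be even, nonnegative, positive on $\overline{B_1}$ and of integral one. Let $\Pi:\R^d\to\R^2$ be linear with $\Pi\Pi^T=I$. For a density $\rho=1+|u|^2$ with $u\in H^1(\R^d)$, define
\[
m=\int\G\rho,\qquad\mu(z)=\frac1m\int g_\sigma(z-\Pi x)\chi(x)\rho(x)\,dx,
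\]
so that $\|\mu\|_1\lesssim1$, and
\begin{equation}\label{def:w}
w_\Pi[\rho](x)=\chi(x)\,(W_\mu*g_\sigma)(\Pi x)-\mathcal P(W_\mu)\,\G(x).
\end{equation}

\begin{lemma}\label{lem:block}
The function $w=w_\Pi[\rho]$ has the following properties.
\begin{itemize}
\item[(i)] $|w|+|\nabla w|\lesssim\e\G$ and $|\nabla^3w|+|\nabla^4w|\lesssim\sigma^{-2}\G$. Moreover
\[
\nabla^2w=-\chi\,\Pi^TS\,\Pi+O(\e\G),\qquad\hbox{with }\ 0\leq S(x)\leq I .
\]
\item[(ii)] If $|x|\leq\frac12$ and $\int_{B(x,\sigma)}\rho\geq\frac12\sigma^{2-\gamma}m$, then $\tr S(x)\geq c_0/2$.
\item[(iii)] If $w\not\equiv0$, then $m\lesssim\sigma^{-2}\int_{B_2}|u-u*\chi|^2$.
\item[(iv)] Suppose $\partial_t\rho=-\dv j$, with $j$ continuous in time with values in $L^1$. Then $w$ is locally Lipschitz in time, and for a.e. $t$
\[
|\partial_t\nabla w|+|\partial_t\nabla^2w|\lesssim\sigma^{-7}\,\G\,\frac1m\int\G|j|,\qquad\int\partial_t\nabla w\cdot j\geq0 .
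\]
\end{itemize}
\end{lemma}

\begin{proof}
Claim (i) follows from Lemma \ref{lem:plane}(i), with $S(x)=(1+\e)^{-1}\big(\e I-\nabla^2(W_\mu*g_\sigma)(\Pi x)\big)$. Under the assumption of (ii) we have $\mu\gtrsim\sigma^{-\gamma}=\e^{-5}$ on $B(\Pi x,\sigma)$, so Lemma \ref{lem:plane}(iii) applies.

On $B_2$ we have $1+|u*\chi|^2\lesssim m$. Hence
\[
\sup\mu\lesssim1+\sigma^{-2}m^{-1}\int_{B_2}|u-u*\chi|^2 .
\]
Since $w\not\equiv0$ forces $\sup\mu>1/\e$, we obtain (iii).

Let $v=m^{-1}\int\G|j|$. Then $\|\mu\|_2\lesssim\sigma^{-1}$ and $\|\partial_t\mu\|_2\lesssim\sigma^{-2}v$. By Lemma \ref{lem:plane}(ii), $\|\partial_tW_\mu\|_2\lesssim\sigma^{-4}v$ and $|\partial_t\mathcal P(W_\mu)|\lesssim\sigma^{-5}v$. As $\|g_\sigma\|_{H^2}\lesssim\sigma^{-3}$, the first bound in (iv) follows.

Finally, replacing $W_\mu$ in \eqref{def:w} by an arbitrary $W\in\mathcal C$ produces a family of functions which does not depend on $\rho$. The integral of such a function against $\rho$ is $m(\int W\mu-\mathcal P(W))$, so $w_\Pi[\rho]$ maximizes this integral. Consequently
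\[
0\leq\int\big(w(t')-w(t)\big)\big(\rho(t')-\rho(t)\big)=\int_t^{t'}\!\!\int\nabla\big(w(t')-w(t)\big)\cdot j(\tau)\,dx\,d\tau .
\]
We divide by $(t'-t)^2$ and let $t'\to t$.
\end{proof}

\section{Collapse rate for $s_c<\frac12$}\label{sec:low}

Let $u$ solve \eqref{NLS} and let $j=2\Im(\bar u\nabla u)$, so that $\partial_t|u|^2=-\dv j$. For a fixed weight $\psi$ with bounded derivatives of orders one to four, the virial identity reads
\begin{equation}\label{virial}
\frac d{dt}\int\nabla\psi\cdot j=\mathcal V(\psi):=4\int\nabla^2\psi(\nabla u,\nabla\bar u)+\int\nabla\Delta\psi\cdot\nabla|u|^2-\frac{2(p-1)}{p+1}\int\Delta\psi\,|u|^{p+1}.
\end{equation}
By the definition of the energy,
\begin{equation}\label{pot}
\frac{2(p-1)}{p+1}\int|u|^{p+1}=(p-1)(K-2E).
\end{equation}
Both cases of Theorem \ref{thm:upper} follow from the next estimate.

\begin{prop}\label{prop:virial}
Let $s_c,\alpha$ be as in Theorem \ref{thm:upper} and let $M>0$. There are $c,C,\ell_0>0$ with the following property. For every $0<\ell\leq\ell_0$, every compact interval $\mathcal I$ and every solution $u\in C(\mathcal I;H^1)$ of mass $M$, there is a Lipschitz function $J:\mathcal I\to\R$ such that
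\begin{equation}\label{J}
|J|\leq C\ell K^{1/2},\qquad J'\geq cK-C\big(|E|+\ell^{-2/\alpha}\big)\quad\hbox{a.e.}
\end{equation}
\end{prop}

\subsection{Proof of Theorem \ref{thm:upper}, assuming Proposition \ref{prop:virial}}
For small $\tau>0$ take $\ell=\tau^{\alpha/(1+\alpha)}$ and $\mathcal I=[T-2\tau,T-\tau/4]$. We may assume $|E|\leq\ell^{-2/\alpha}$. Let $0\le\zeta\le1$ vanish at the ends of $\mathcal I$, equal one on $[T-\tau,T-\tau/2]$, and satisfy $|\zeta'|\leq4/\tau$. Multiplying \eqref{J} by $\zeta^2$ and integrating by parts,
\[
\int\zeta^2K\,dt\lesssim\frac\ell\tau\int\zeta K^{1/2}\,dt+\tau\ell^{-2/\alpha}.
\]
The Cauchy-Schwarz inequality then gives
\[
\tau\int_{T-\tau}^{T-\tau/2}K\,dt\lesssim\ell^2+\tau^2\ell^{-2/\alpha}=2\tau^{\frac{2\alpha}{1+\alpha}} .
\]
Summing over $\tau=2^{-n}(T-t)$, $n\geq0$, we get \eqref{rate}. \qed

\subsection{Proof of Proposition \ref{prop:virial} for $s_c<\frac12$}
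We use the following construction.

\begin{lemma}[{\cite[Lemmas 2.1, 2.3 and (2.8)]{LY}}]\label{lem:LY}
Let $m\geq0$ with $\sqrt m\in H^1(\R)$ and $\int m=M>0$, and let $F(z)=\int_{-\infty}^zm$. Let $g_\theta$ be the $L^2$ projection of $F/\theta$ onto the closed convex set $\{g\in F/\theta+L^2:\ g'\leq1\}$. For $L>1$ and $\theta_1=e^L\theta_0>0$ put $G=\frac1L\int_{\theta_0}^{\theta_1}g_\theta\frac{d\theta}\theta$. Then
\[
0\leq G\leq\frac M{\theta_0},\qquad0\leq G'\leq1,\qquad G'=1\hbox{ on }\{m\geq\theta_1\},\qquad\int|G''m'|\lesssim\frac1L\|(\sqrt m)'\|_2^2,
\]
with an absolute constant, and $\|G''\|_2$ is bounded in terms of $\theta_0,\theta_1$ and $\|\sqrt m\|_{H^1}$.
\end{lemma}

Let $m_i(t,z)$ and $q_i(t,z)$ be the integrals of $|u|^2$ and of $j_i$ over the hyperplane $\{x_i=z\}$. Then $\|(\sqrt{m_i})'\|_2\leq\|\partial_iu\|_2$. Let $F_i,G_i$ be given by the lemma with $\theta_1=1/\ell$. Define $\psi(t)$ by $\partial_i\psi=-G_i(t,x_i)$, and set $J=\int\nabla\psi\cdot j$. For fixed $L$, the first bound in \eqref{J} holds.

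Since $\partial_tF_i=-q_i\in C(\mathcal I;L^2)$, the convex sets in the lemma do not depend on time. Projections onto convex sets are Lipschitz and monotone. So, as in \cite{Y,LY}, $G_i$ is Lipschitz in time for the $L^2$ distance and $\int\partial_tG_i\,q_i\leq0$. Identity \eqref{virial} holds for each frozen weight $\psi(t)$ by mollification, because $G_i''\in L^2$ and $m_i\in C(\mathcal I;H^1)$. Thus $J$ is Lipschitz and $J'\geq\mathcal V(\psi)$. By \eqref{pot},
\[
J'\geq d(p-1)(K-2E)-\Big(4+\frac CL\Big)K-C\sum_{i=1}^d\int_{\{m_i(x_i)<\theta_1\}}|u|^{p+1}.
\]
Let $b=(d-1)(p-1)/4$. Then $b<1$ and $\frac{p-1}{2(1-b)}=\frac2{\alpha_1}$. The Gagliardo-Nirenberg inequality on each hyperplane, followed by the H\"older and Young inequalities, gives for any $\delta>0$
\[
\int_{\{m_i(x_i)<\theta_1\}}|u|^{p+1}\leq C\theta_1^{\frac{p-1}2}M^{1-b}K^b\leq\delta K+C_\delta M\ell^{-2/\alpha_1}.
\]
Since $d(p-1)>4$, we obtain \eqref{J} by fixing $L$ large and $\delta$ small. \qed

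\section{Collapse rate for $s_c>\frac12$}\label{sec:high}

We now prove Proposition \ref{prop:virial} for $\frac12<s_c<1$ and $0<\alpha<1-s_c$. Fix $\gamma\in(0,\frac18)$ so small that
\begin{equation}\label{c1}
2c_1:=1-\alpha-\frac{2s_c}{2-4\gamma}>0 .
\end{equation}
We use a large constant $\Omega$ and a small constant $\delta\in(0,1)$, which depend only on $d,p,\alpha$. The number $\ell_0$ is chosen last. Here $o(1)$ denotes a quantity which tends to zero with $\ell$, uniformly in $u$ and $\mathcal I$.

For a small constant $\kappa>0$ define the concentration set
\[
\mathcal D(t)=\Big\{x:\ \int_{B(x,r)}|u(t)|^2>\kappa r^{2s_c}\ \hbox{ for some }0<r\leq\ell^{1/\alpha}\Big\}.
\]

\begin{lemma}\label{lem:out}
If $\kappa=\kappa(\delta,d,p)$ is small, then $\int_{\R^d\setminus\mathcal D}|u|^{p+1}\leq\delta(K+M\ell^{-2/\alpha})$.
\end{lemma}

\begin{proof}
We use Hedberg's argument \cite{He}. Let $\mathcal M$ be the maximal function of $|\nabla u|$. Comparing $u(x)$ with its average on $B(x,r)$, for a.e. $x\notin\mathcal D$ and all $r\leq\ell^{1/\alpha}$ we have
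\[
|u(x)|\leq C\kappa^{1/2}r^{-\frac2{p-1}}+Cr\mathcal M(x).
\]
If $u(x)\neq0$, let $r$ be the radius for which the first term equals $|u(x)|/2$, so that $r^2|u(x)|^{p-1}\sim\kappa^{(p-1)/2}$. Either $r>\ell^{1/\alpha}$, or $|u(x)|\lesssim r\mathcal M(x)$. In both cases
$|u|^{p+1}\lesssim\kappa^{(p-1)/2}(\ell^{-2/\alpha}|u|^2+\mathcal M^2)$ at $x$, and we integrate.
\end{proof}

\subsection{Construction of the weight}
Starting from $r_0=\ell$, define
\[
L_n=\log\frac1{r_n},\quad\sigma_n=L_n^{-1/40},\quad r_{n+1}=\sigma_n^{1+\gamma}r_n,\quad\e_n=\sigma_n^{\gamma/5},\quad\omega_n=\Omega\,\frac{L_{n+1}-L_n}{L_n}.
\]
For small $\ell$ we have $1\leq L_{n+1}-L_n\leq\log L_n$, and therefore
\begin{equation}\label{sums}
\omega_n\sigma_n^{-7}\leq L_n^{-3/4},\qquad\sum_n\omega_n\e_n+\sum_nL_n^{-3/2}=o(1),\qquad\sum_{l<n}L_l^{-3/4}\frac{r_n}{r_l}\lesssim L_n^{-3/4}.
\end{equation}
For the second bound compare with $\int_{L_0}^\infty L^{-1-\gamma/200}\,dL$. For the third use $L_n/L_l\leq1+L_n-L_l$.

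By the Sobolev embedding, $\int_{B(x,r)}|u|^2\lesssim r^{1+s_c}\|u\|_{H^1}^2$. As $1+s_c>2s_c$, there is an integer $N$ such that every radius occurring in the definition of $\mathcal D(t)$, $t\in\mathcal I$, exceeds $r_N$. No constant in \eqref{J} will depend on $N$.

In the space of symmetric $d\times d$ matrices take a lattice of mesh $\e_n$. Take also a smooth nonnegative partition of unity $\{\zeta_{n,D}\}_D$, indexed by the lattice, such that $\zeta_{n,D}$ is supported within $C\e_n$ of $D$ and has gradient $O(1/\e_n)$. If $\lambda_2(D)\geq\delta$, let the rows of $\Pi_D$ be orthonormal eigenvectors for the two largest eigenvalues of $D$. Then
\begin{equation}\label{PiD}
\Pi_D^T\Pi_D\leq\delta^{-1}D_+ .
\end{equation}
With $\rho=1+|u(t)|^2$, let $w_{n,D,y}=w_{\Pi_D}[\rho(y+r_n\,\cdot)]$ be the weight \eqref{def:w} for $\sigma=\sigma_n$. If $\lambda_2(D)<\delta$, let $w_{n,D,y}=0$. We define recursively $A_0=I$ and
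\begin{equation}\label{def:psi}
\psi_n(x)=\omega_nr_n^2\int\sum_D\zeta_{n,D}(A_n(y))\,w_{n,D,y}\Big(\frac{x-y}{r_n}\Big)\frac{dy}{r_n^d},\qquad A_{n+1}=A_n+\nabla^2\psi_n .
\end{equation}
Finally we set $\psi=\sum_{n<N}\psi_n$, so that $\nabla^2\psi=A_N-I$, and $J=\int\nabla\psi\cdot j$.

By Lemma \ref{lem:block}(i), $|\nabla\psi|\lesssim\sum\omega_n\e_nr_n\lesssim\ell$, which is the first bound in \eqref{J}. Since $\rho\geq1$, the time derivatives in Lemma \ref{lem:block}(iv) are bounded uniformly in $y$. By induction on $n$, $\nabla\psi_n$ and $A_n$ are Lipschitz in time with values in $L^\infty$. Hence $J$ is Lipschitz, and for a.e. $t$
\begin{equation}\label{Jprime}
J'=4\int\nabla^2\psi(\nabla u,\nabla\bar u)-\frac{2(p-1)}{p+1}\int\Delta\psi\,|u|^{p+1}\underbrace{-\int\Delta^2\psi\,|u|^2}_{=:\,\mathcal B}+\underbrace{\int\partial_t\nabla\psi\cdot j}_{=:\,\mathcal T}.
\end{equation}

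\subsection{Pointwise estimates for the Hessian}
Fix $t$, and let $m_n(x)=\int\G((x'-x)/r_n)\rho(x')\,dx'$. We call the index $n$ \emph{dense} at $x$ if
\[
\int_{B(x,\sigma_nr_n)}\rho\geq\sigma_n^{2-\gamma}m_n(x).
\]

\begin{lemma}\label{lem:count}
If $x\in\mathcal D$, the sum of the $\omega_n$ over the indices $n<N$ which are dense at $x$ is at least $c_1\Omega$.
\end{lemma}

\begin{proof}
The sequence $m_n(x)$ is nonincreasing, and $m_0(x)\leq M+C$. For $|e|\geq\sigma_n$ we have $\G(\sigma_n^{-1-\gamma}e)\leq\exp(2-\sigma_n^{-\gamma})\G(e)\leq\sigma_n^2\G(e)$. So, if $n$ is not dense,
\[
m_{n+1}\leq\int_{B(x,\sigma_nr_n)}\rho+\sigma_n^2m_n\leq2\sigma_n^{2-\gamma}m_n\leq\Big(\frac{r_{n+1}}{r_n}\Big)^{2-4\gamma}m_n .
\]
Take $r$ as in the definition of $\mathcal D$, and $q<N$ with $r_{q+1}<r\leq r_q$. Then $m_q(x)\geq e^{-2}\kappa r_{q+1}^{2s_c}$. Taking logarithms,
\[
(2-4\gamma)\sum_{n<q\ \mathrm{not\ dense}}(L_{n+1}-L_n)\leq2s_cL_{q+1}+C(M,\kappa).
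\]
Moreover $L_0\leq\alpha L_{q+1}$ and $L_{q+1}=(1+o(1))L_q$. By \eqref{c1},
\[
\sum_{n<q\ \mathrm{dense}}(L_{n+1}-L_n)\geq L_q-L_0-\frac{2s_cL_{q+1}+C}{2-4\gamma}\geq(2c_1-o(1))L_q .
\]
The claim follows since $L_n\leq L_q$ for $n<q$.
\end{proof}

\begin{lemma}\label{lem:hess}
If $\Omega$ is large and $\ell$ is small, then $-\delta I\leq A_N\leq(1+\delta)I$ on $\R^d$, and $\tr A_N\leq1+3d\delta$ on $\mathcal D$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:block}(i) and \eqref{sums},
\[
r_n|\nabla A_n|\lesssim\sum_{l<n}\omega_l\sigma_l^{-2}\frac{r_n}{r_l}\lesssim L_n^{-3/4}\leq\e_n .
\]
Thus $|D-A_n(x)|\lesssim\e_n$ whenever $|x-y|\leq2r_n$ and $\zeta_{n,D}(A_n(y))\neq0$. We insert Lemma \ref{lem:block}(i) in \eqref{def:psi}, and we use \eqref{PiD} and $\int\chi=1$. This gives
\begin{equation}\label{step}
A_{n+1}=A_n-\omega_nH_n+O(\omega_n\e_n),\qquad0\leq H_n\leq\delta^{-1}\big((A_n)_++C\e_nI\big).
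\end{equation}
Here $H_n(x)$ is the average of the matrices $\Pi_D^TS\,\Pi_D$ with weights $\zeta_{n,D}(A_n(y))\,r_n^{-d}\chi((x-y)/r_n)$. The matrix is understood to be zero if $\lambda_2(D)<\delta$.

Let $e_n=C\delta^{-1}\omega_n\e_n$. For small $\ell$ we have $\sum e_n\leq\delta$ and $\omega_n\leq\delta$, and \eqref{step} yields
\[
A_n-(A_n)_+-e_nI\leq A_{n+1}\leq A_n+e_nI .
\]
By induction,
\begin{equation}\label{mono}
-\delta I\leq A_N\leq A_n+\delta I\qquad\hbox{for all }n\leq N.
\end{equation}
The case $n=0$ is the first claim.

Let $x\in\mathcal D$, and suppose that $\lambda_2(A_n(x))\geq2\delta$ for all $n<N$. Then every $D$ occurring in $H_n(x)$ has $\lambda_2(D)\geq\delta$. If $|x-y|\leq r_n/2$, then $m_n(x)\geq\frac12m_n(y)$. So, if $n$ is dense at $x$, Lemma \ref{lem:block}(ii) applies for all these $y$, and
\[
\tr H_n(x)\geq c_2:=\frac{c_0}2\int_{B_{1/2}}\chi .
\]
By \eqref{step} and Lemma \ref{lem:count}, $\tr A_N(x)\leq d+d\delta-c_1c_2\Omega$. For $\Omega=4d/(c_1c_2)$ this contradicts \eqref{mono}. Hence $\lambda_2(A_n(x))<2\delta$ for some $n$, and $\lambda_2(A_N(x))\leq3\delta$ by \eqref{mono}. Since the largest eigenvalue is at most $1+\delta$, the second claim follows.
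\end{proof}

\subsection{Estimate of the remainders}\ 

\noindent\emph{Estimate for the term $\mathcal B$.} Let $\chi_r=r^{-d}\chi(\cdot/r)$. By Lemma \ref{lem:block}(i) and (iii),
\[
\Big|\int\Delta^2w_{n,D,y}(x)\,|u(y+r_nx)|^2\,dx\Big|\lesssim\sigma_n^{-4}\int_{B_2}|u-u*\chi_{r_n}|^2(y+r_nx)\,dx .
\]
Since $\chi$ is even, $|1-\hat\chi(\xi)|\lesssim\min(1,|\xi|^2)$. As $r_{n+1}\leq r_n/2$, it follows that $\sum_nr_n^{-2}|1-\hat\chi(r_n\xi)|^2\lesssim|\xi|^2$. Integrating in $y$ and using the Plancherel identity,
\begin{equation}\label{estB}
|\mathcal B|\lesssim\sum_n\omega_n\sigma_n^{-4}r_n^{-2}\|u-u*\chi_{r_n}\|_2^2\lesssim L_0^{-3/4}K=o(1)K .
\end{equation}

\noindent\emph{Estimate for the term $\mathcal T$.} Put
\[
\G_n=r_n^{-d}\G(\cdot/r_n),\qquad v_n=\frac{\G_n*|j|}{\G_n*\rho},\qquad X_n=r_n\int|\partial_tA_n|\,(\G_n*|j|).
\]
The density $\rho(y+r_n\cdot)$ has current $r_n^{-1}j(y+r_n\cdot)$. In \eqref{def:psi} the time derivative falls either on $w_{n,D,y}$ or on $\zeta_{n,D}(A_n(y))$. By Lemma \ref{lem:block}(iv), the first contribution to $\mathcal T$ is nonnegative. For the second we use $|\nabla\zeta_{n,D}|\lesssim1/\e_n$ and $|\nabla w_{n,D,y}|\lesssim\e_n\G$. We get
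\[
\mathcal T\geq-C\sum_n\omega_nX_n .
\]
In the same way,
\[
|\partial_tA_n|\lesssim\sum_{l<n}\omega_l\sigma_l^{-7}\,\G_l*\Big(\frac{v_l}{r_l}+|\partial_tA_l|\Big).
\]
For $l<n$ we have $\G_l*\G_n\lesssim\G_l$, because $\G_l(x-y)\leq e^{|y|/r_l}\G_l(x)$ and $r_n\leq r_l/2$. By the Cauchy-Schwarz inequality,
\[
\int v_l\,(\G_l*|j|)\leq\int\G_l*\frac{|j|^2}\rho\lesssim K .
\]
Moving each convolution with $\G_l$ onto the factor $\G_n*|j|$, we find
\[
X_n\lesssim\sum_{l<n}L_l^{-3/4}\frac{r_n}{r_l}(K+X_l),\qquad X_0=0 .
\]
By induction and \eqref{sums}, $X_n\leq CL_n^{-3/4}K\leq K$ for small $\ell$. Therefore
\begin{equation}\label{estT}
\mathcal T\geq-CK\sum_nL_n^{-3/2}=-o(1)K .
\end{equation}

\subsection{Proof of Proposition \ref{prop:virial} for $s_c>\frac12$}
Lemma \ref{lem:hess} gives
\[
\nabla^2\psi\geq-(1+\delta)I,\qquad-\Delta\psi\geq d-1-3d\delta-d\,\mathbf 1_{\R^d\setminus\mathcal D}.
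\]
We insert these bounds in \eqref{Jprime}, together with \eqref{pot}, \eqref{estB}, \eqref{estT} and Lemma \ref{lem:out}. The result is
\[
J'\geq\big((d-1)(p-1)-4-C\delta-o(1)\big)K-C\big(|E|+M\ell^{-2/\alpha}\big),\qquad C=C(d,p).
\]
The condition $s_c>\frac12$ means exactly that $(d-1)(p-1)>4$. Choosing $\delta$ and then $\ell_0$ small, we get \eqref{J}. This completes the proof of Theorem \ref{thm:upper}. \qed

\section{Collapse of cylindrically symmetric solutions}\label{sec:example}

This section contains the proof of Theorem \ref{thm:example}, and its notation is independent of the previous ones. Let $\alpha=\alpha_k$, $n=d-k$, $\varrho=|\bar x|$ and $f(u)=|u|^{p-1}u$. Then
\[
\frac2{p-1}-\frac n2=\frac{k\alpha}2>0,
\]
so $p$ is mass-subcritical in $\R^n$. The Ground State $Q$ on $\R^n$, the operators $L_\pm$ and the class $\mathcal Y$ are described in Appendix \ref{app}. By time reversal it suffices to construct a solution on an interval $(0,t_0]$ which blows up as $t\to0$.

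\subsection{The approximate solution}
Given parameters $\lambda,r,\beta,\phi$, we lift a function $v$ on $\R^n$ to $\R^d$ by
\[
[v](x)=\lambda^{-\frac2{p-1}}e^{i\phi+i\beta y_1}v(y),\qquad y=\Big(\frac{\varrho-r}\lambda,\frac z\lambda\Big).
\]
Let $h=\lambda/r$, and let $s$ be the rescaled time, $\partial_s=\lambda^2\partial_t$. For a large integer $N$ we look for
\[
P=Q+\sum_{l=1}^Nh^lP_l(\beta,y),\qquad a=\sum_{l=1}^Nh^la_l(\beta),\qquad b=\sum_{l=1}^Nh^lb_l(\beta),
\]
and we impose
\begin{equation}\label{laws}
\lambda_s=a\lambda,\qquad\beta_s=b,\qquad r_s=2\beta\lambda,\qquad\phi_s=1+\beta^2 .
\end{equation}
Thus $h_s=h(a-2\beta h)$. Write $\mathcal S(u)=iu_s+\lambda^2(\Delta u+f(u))$ and $\Lambda=\frac2{p-1}+y\cdot\nabla$. A direct computation shows that $\mathcal S([P])$ is the lift of
\begin{equation}\label{profile}
\Delta P-P+f(P)+\frac{kh}{1+hy_1}(\partial_1+i\beta)P+(\beta a-b)y_1P-ia\Lambda P+i(h_s\partial_h+b\,\partial_\beta)P .
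\end{equation}
We expand \eqref{profile} in powers of $h$, using $f(P)=Q^pf(P/Q)$ and the Taylor series of $f$ at $1$. The coefficient of $h^l$ is
\[
-L_+\Re P_l-iL_-\Im P_l+(\beta a_l-b_l)y_1Q-ia_l\Lambda Q+F_l .
\]
Here $F_l$ is determined by the terms of lower order, and by induction it is a polynomial in $\beta$ with coefficients in $\mathcal Y$. We have $(y_1Q,\partial_1Q)=-\frac12\|Q\|_2^2$ and $(\Lambda Q,Q)=\frac{k\alpha}2\|Q\|_2^2$. So real $a_l,b_l$ can be chosen to meet the solvability conditions of Lemma \ref{lem:solve}, and then $P_l$ can be chosen to cancel this coefficient. From $F_1=k(\partial_1Q+i\beta Q)$ we find
\[
a_1=\frac{2\beta}\alpha,\qquad b_1=\frac2\alpha(\beta^2-\beta_*^2),\qquad\beta_*:=\sqrt{k\alpha}\,\frac{\|\partial_1Q\|_2}{\|Q\|_2}.
\]

With $h$ as the independent variable, and for $\beta$ near $\beta_*$, \eqref{laws} becomes
\[
h\frac{d\beta}{dh}=\frac{\beta^2-\beta_*^2}{(1-\alpha)\beta}+O(h),\qquad h\frac d{dh}\log(r\lambda^{-\alpha})=O(h).
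\]
The value $\beta_*$ is attracting as $\log h\to-\infty$. Hence there is a solution for small $h$ with $\beta\to\beta_*$ and $r\lambda^{-\alpha}\to1$ as $h\to0$. For this solution $\lambda^\alpha\lambda_t\to2\beta_*/\alpha$. We may thus choose the origin of time so that, as $t\to0$,
\begin{equation}\label{asym}
\frac{\lambda^{1+\alpha}}t\to\frac{2(1+\alpha)\beta_*}\alpha,\qquad\frac h{\lambda^{1-\alpha}}\to1,\qquad\frac{h_s}{h^2}\to\frac{2(1-\alpha)\beta_*}\alpha .
\end{equation}

From now on $0<t\leq t_0$, where $t_0$ is small depending on $N$. \emph{The constants below are independent of $N$}, except in terms denoted by $O(h^\infty)$, which decay faster than every power of $h$.

Let $\tilde P=\vartheta(hy)P$, where $\vartheta\in C_c^\infty(B_{1/4})$ is radial and equals one near the origin. Put
\[
U=[\tilde P],\qquad\|\eta\|_\lambda^2=\|\eta\|_2^2+\lambda^2\|\nabla\eta\|_2^2 .
\]
For $v$ supported in $\{|y|\leq1/(4h)\}$ we have
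\begin{equation}\label{lift}
\|[v]\|_2^2=|\mathbb S^k|\,(r\lambda^{-\alpha})^k\int|v|^2(1+hy_1)^k\,dy,\qquad\|[v]\|_\lambda\sim\|v\|_{H^1(\R^n)} .
\end{equation}
We call $\{|y|\leq h^{-\varkappa}\}$ the inner region. If $\varkappa=\varkappa(N)>0$ is small, then in this region $\tilde P=P$ and
\begin{equation}\label{inner}
|P-Q|\leq\frac Q2,\qquad|P_s|+\sum_{l\leq3}|\nabla^l(P-Q)|\leq Ch\langle y\rangle^CQ .
\end{equation}
Indeed $P_1$ does not depend on $N$, and the higher terms are $o(hQ)$ there. In particular the Taylor expansion of $f$ is legitimate in the inner region, also after one derivative. Outside it, $Q$, $\tilde P$, their derivatives and all terms of \eqref{profile} are $O(h^\infty)$ in $H^1\cap L^\infty$. Therefore
\begin{equation}\label{error}
\|\mathcal S(U)\|_\lambda\leq h^N .
\end{equation}

\subsection{Estimate of the remainder}

\begin{prop}\label{prop:unif}
There are $N>4$ and $t_0>0$ such that, for every $t_1\in(0,t_0)$, the solution of \eqref{NLS} with $u(t_1)=U(t_1)$ exists on $[t_1,t_0]$ and satisfies $\|u-U\|_\lambda\leq Ch^{N/2-1}$ there, with $C$ independent of $t_1$.
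\end{prop}

\begin{proof}
\emph{Modulation.} The solution is a function of $(t,\varrho,|z|)$. We write
\[
u=V+\eta,\qquad V=e^{i\theta}U(t,\varrho-\lambda\xi,z),\qquad Z_0=iV,\quad Z_1=\lambda\partial_\varrho V .
\]
In this proof $y$ and $[\,\cdot\,]$ refer to the parameters $r+\lambda\xi$ and $\phi+\theta$, so that $V=[\tilde P]$. Up to errors of size $h$, $Z_0$ and $Z_1$ are the lifts of $iQ$ and $\partial_1Q+i\beta Q$. Their Gram matrix is thus uniformly invertible. By the implicit function theorem, the conditions
\begin{equation}\label{orth}
(\eta,Z_0)=(\eta,Z_1)=0
\end{equation}
determine $C^1$ functions $\theta(t),\xi(t)$, vanishing at $t_1$, as long as
\begin{equation}\label{boot}
\mathcal J:=\|\eta\|_\lambda^2+h^2(\theta^2+\xi^2)\leq h^N .
\end{equation}
We will show that if \eqref{boot} holds on $[t_1,t]$, then $\mathcal J(t)\leq\frac12h^N$. The proposition then follows by continuity and the blow-up alternative.

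Let $F(u)=|u|^{p+1}/(p+1)$, let $f'$ be the real differential of $f$, and put
\[
g=f(V+\eta)-f(V),\qquad\mathcal N=g-f'(V)\eta,\qquad\Phi=F(V+\eta)-F(V)-\Re(f(V)\bar\eta).
\]
We have $\lambda^2|V|^{p-1}\lesssim1$ and $\|\cdot\|_{p+1}\lesssim\lambda^{-1}\|\cdot\|_\lambda$. If $N>2/(1-\alpha)$, then \eqref{boot} gives $\|\eta\|_\lambda=o(\lambda)$ as $t\to0$. Hence, for all $\varphi\in H^1$,
\begin{equation}\label{nonlin}
\lambda^2\|\eta\|_{p+1}^{p+1}=o(1)\|\eta\|_\lambda^2,\qquad\lambda^2\int|g||\varphi|\lesssim\|\eta\|_\lambda\|\varphi\|_\lambda,\qquad\lambda^2\int|\Phi|\lesssim\|\eta\|_\lambda^2 .
\end{equation}
The translation in $\varrho$ only changes the coefficient $k/\varrho$ of the Laplacian, by $O(\lambda|\xi|/r^2)$. Set $m_0=\theta_s$ and $m_1=-\xi_s-a\xi$. By \eqref{error},
\[
\mathcal S(V)=i(m_0Z_0+m_1Z_1)+R,\qquad\|R\|_\lambda\lesssim h^N+h^2|\xi| .
\]
Therefore
\begin{equation}\label{eta}
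\eta_s=-iG-m_0Z_0-m_1Z_1+iR,\qquad G:=-\lambda^2(\Delta\eta+g).
\end{equation}
We differentiate \eqref{orth}, using \eqref{nonlin} and $\|\partial_sZ_l\|_2\lesssim1+|m_0|+|m_1|$. This gives
\begin{equation}\label{mod}
|m_0|+|m_1|\lesssim\|\eta\|_\lambda+h^2|\xi|+h^N,\qquad\big|\partial_s\big(h^2(\theta^2+\xi^2)\big)\big|\lesssim h\mathcal J+h^{2N-1}.
\end{equation}

\noindent\emph{The functional and its coercivity.} Let $\Theta=\vartheta_1(\varrho/r)\nabla\varrho$, where $\vartheta_1\in C_c^\infty(0,\infty)$ takes values in $[0,1]$ and equals one on $[\frac12,2]$. Then $\Theta=\nabla\varrho$ near the support of $V$. Define the symmetric operators
\[
\mathcal A=1+\beta^2+i\beta\lambda(2\Theta\cdot\nabla+\dv\Theta),\qquad\mathcal L=-\lambda^2\Delta-\lambda^2f'(V)+\mathcal A,
\]
and the functional
\[
\mathcal F=\lambda^2\Big(\frac12\|\nabla\eta\|_2^2-\int\Phi\Big)+\frac12(\mathcal A\eta,\eta).
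\]
For every $\e>0$ we have $|\Phi-\frac12\Re(\bar\eta f'(V)\eta)|\leq\e|V|^{p-1}|\eta|^2+C_\e|\eta|^{p+1}$. So by \eqref{nonlin}, up to an error $o(1)\|\eta\|_\lambda^2$, $2\mathcal F$ equals
\[
\|\lambda\nabla\eta-i\beta\Theta\eta\|_2^2+\int\big(1+\beta^2(1-|\Theta|^2)\big)|\eta|^2-\lambda^2(f'(V)\eta,\eta).
\]
We split this form with cut-offs $\chi_i^2+\chi_o^2=1$, which separate the interior and the exterior of the tube $|y|\sim h^{-1/2}$. The error is $O(h)\|\eta\|_2^2$. On $\chi_o\eta$ the form is coercive, because the potential is $o(1)$ there. For $\chi_i\eta=[v]$, by \eqref{lift}, the form equals
\[
|\mathbb S^k|\big((L_+\Re v,\Re v)+(L_-\Im v,\Im v)\big)+o(1)\|v\|_{H^1}^2 .
\]
By \eqref{orth}, $(v,iQ)$ and $(v,\partial_1Q)$ are $o(1)\|\eta\|_2$. By symmetry, $(v,\partial_lQ)=0$ for $l\geq2$. Also $|(v,Q)|\lesssim|(\eta,V)|+o(1)\|\eta\|_2$. Hence \eqref{coerc} gives $\|\eta\|_\lambda^2\leq C\mathcal F+C(\eta,V)^2$.

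To bound $(\eta,V)$ we use the conservation of mass:
\[
2(\eta,V)+\|\eta\|_2^2=\|U(t_1)\|_2^2-\|V(t)\|_2^2 .
\]
Now $\|V\|_2^2-\|U\|_2^2=O(h|\xi|)$. By \eqref{error} and \eqref{asym}, $\|U\|_2^2$ varies on $[t_1,t]$ by at most $C\int h^N\,ds\lesssim h^{N-1}$. We conclude that
\begin{equation}\label{lower}
\|\eta\|_\lambda^2\leq C\mathcal F+Ch^2\xi^2+Ch^{2N-2}.
\end{equation}

\noindent\emph{Estimate for $\mathcal F_s$.} The bracket in $\mathcal F$ equals $E(u)-E(V)+(\Delta V+f(V),\eta)$. So the conservation of energy and \eqref{virial} justify the following computation for $H^1$ solutions. Since $\lambda_s/\lambda$, $r_s/r$ and $\beta_s$ are $O(h)$,
\begin{equation}\label{Fs}
\mathcal F_s=(G+\mathcal A\eta,\eta_s)-\lambda^2(\mathcal N,V_s)+O(h\|\eta\|_\lambda^2).
\end{equation}
Let $\mathcal X=i(1+\beta^2)-2\beta\lambda\Theta\cdot\nabla$, so that $i\mathcal A=\mathcal X-\beta\lambda\dv\Theta$. The derivatives of $\Phi$ with respect to $\eta$ and $V$ are $g$ and $\mathcal N$. Its gauge invariance and the chain rule give
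\[
(\mathcal X\eta,g)+(\mathcal XV,\mathcal N)=2\beta\lambda\int\Phi\,\dv\Theta .
\]
We have $\lambda^l|\nabla^l\Theta|\lesssim h^l$. After an integration by parts in the kinetic term, \eqref{nonlin} yields
\[
(G+\mathcal A\eta,-iG)=(i\mathcal A\eta,G)=\lambda^2(\mathcal N,\mathcal XV)+O(h\|\eta\|_\lambda^2).
\]
We insert \eqref{eta} in \eqref{Fs} and use $G+\mathcal A\eta=\mathcal L\eta-\lambda^2\mathcal N$. This gives
\begin{equation}\label{Fs2}
\mathcal F_s=-\lambda^2(\mathcal N,Y)-\sum_{l=0,1}m_l(\eta,\mathcal LZ_l)+(G+\mathcal A\eta,iR)+O(h\|\eta\|_\lambda^2),
\end{equation}
where, by \eqref{laws},
\[
Y:=V_s-\mathcal XV-m_0Z_0-m_1Z_1=\big[\tilde P_s+i(b-\beta a)y_1\tilde P-a\Lambda\tilde P\big].
\]

In the inner region \eqref{inner} gives $|Y|\lesssim h\langle y\rangle^C|V|$ and $\lambda^2|V|^{p-1}\sim Q^{p-1}$. Moreover $|\mathcal N|\lesssim|V|^{p-2}|\eta|^2+\mathbf 1_{\{p>2\}}|\eta|^p$. Hence $\lambda^2|\mathcal N||Y|\lesssim h(|\eta|^2+\lambda^2|\eta|^{p+1})$ there. Outside this region $Y=O(h^\infty)$ in $L^2\cap L^\infty$, and $|\mathcal N|\lesssim\lambda^{-2}|\eta|+|\eta|^p$. So the first term in \eqref{Fs2} is $O(h\|\eta\|_\lambda^2)+O(h^\infty)$.

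Near the support of $V$,
\[
\mathcal L[v]=\Big[-\Delta v+v-f'(\tilde P)v-\frac{k\lambda}\varrho\partial_1v\Big].
\]
Since $L_-Q=L_+\partial_1Q=0$, \eqref{inner} gives $\|\mathcal LZ_l\|_2\lesssim h$. The third term in \eqref{Fs2} is $O(\|\eta\|_\lambda\|R\|_\lambda)$ by \eqref{nonlin}. Together with \eqref{mod}, these bounds give
\begin{equation}\label{upper}
|\mathcal F_s|\lesssim h\mathcal J+h^{2N-1}.
\end{equation}

\noindent\emph{Conclusion.} The quantities $\mathcal F,\theta,\xi$ vanish at $t_1$, and $ds\lesssim h^{-2}dh$ by \eqref{asym}. From \eqref{boot}, \eqref{mod}, \eqref{lower} and \eqref{upper} we obtain
\[
\mathcal J(t)\leq C\int_{s(t_1)}^{s(t)}h^{N+1}\,ds+Ch^{2N-2}\leq\Big(\frac CN+Ch^{N-2}\Big)h^N .
\]
As $C$ does not depend on $N$, this is at most $\frac12h^N$ if we fix $N$ large and then $t_0$ small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:example} and Corollary \ref{cor}}
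Apply Proposition \ref{prop:unif} along a sequence $t_1\to0$. On compact subintervals of $(0,t_0]$ the solutions are bounded in $L^\infty H^1$, and their time derivatives are bounded in $L^\infty H^{-1}$. A subsequence thus converges at every time, weakly in $H^1$ and strongly in $L^{p+1}_{loc}$. The limit $u$ is a locally bounded weak $H^1$ solution on $(0,t_0]$, with the same symmetry. By uniqueness in this class, see \cite[Section 4.2]{Caz}, it belongs to $C((0,t_0];H^1)$.

By weak lower semicontinuity, $\|u-U\|_\lambda\to0$ as $t\to0$. Hence \eqref{lift} gives
\[
\lambda^2\|\nabla u\|_2^2\to|\mathbb S^k|\big(\|\nabla Q\|_2^2+\beta_*^2\|Q\|_2^2\big),\qquad|u|^2\rightharpoonup|\mathbb S^k|\,\|Q\|_2^2\,\delta_0 .
\]
By \eqref{asym}, the solution $\bar u(t_0-t)$ has the properties stated in Theorem \ref{thm:example}, with $T=t_0$.

Finally, \eqref{rate} implies $\nu(u)\leq1/(1+\alpha)$. In case (ii) of Theorem \ref{thm:upper} we let $\alpha\to\alpha_2$. The solutions just constructed for $k=1,2$ have $\nu(u)=1/(1+\alpha_k)$, and Corollary \ref{cor} follows. \qed

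\appendix
\section{Properties of the linearized operators}\label{app}

Let $1<p<1+4/n$, and let $Q$ be the positive radial decaying solution of $\Delta Q-Q+Q^p=0$ in $\R^n$. It is smooth, $Q\sim\langle y\rangle^{-(n-1)/2}e^{-|y|}$, and all its derivatives are $O(Q)$. Put
\[
L_+=-\Delta+1-pQ^{p-1},\qquad L_-=-\Delta+1-Q^{p-1}.
\]
By \cite{We,Kw}, the kernel of $L_-$ is spanned by $Q$ and that of $L_+$ by the $\partial_lQ$. Moreover, for some $c,C>0$ and all $v\in H^1(\R^n)$,
\begin{equation}\label{coerc}
(L_+\Re v,\Re v)+(L_-\Im v,\Im v)\geq c\|v\|_{H^1}^2-C\Big((v,Q)^2+(v,iQ)^2+\sum_{l=1}^n(v,\partial_lQ)^2\Big).
\end{equation}
Let $\mathcal Y$ be the space of smooth functions which are radial in $(y_2,\dots,y_n)$, and each of whose derivatives (including the function itself) is $O(\langle y\rangle^CQ)$ for some $C$.

\begin{lemma}\label{lem:solve}
Let $F\in\mathcal Y$ be real. If $(F,\partial_1Q)=0$, then $L_+v=F$ has a solution in $\mathcal Y$. If $(F,Q)=0$, the same holds for $L_-v=F$.
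\end{lemma}

\begin{proof}
By symmetry $(F,\partial_lQ)=0$ for $l\geq2$. The Fredholm alternative gives a unique $H^2$ solution orthogonal to the kernel, and it has the symmetry of $F$. By elliptic regularity it is smooth and tends to zero at infinity. For $m\geq1$ and large $|y|$ we have $L_\pm(|y|^me^{-|y|})\geq m|y|^{m-1}e^{-|y|}$. For $m$ large, the maximum principle outside a large ball then gives $|v|\lesssim\langle y\rangle^me^{-|y|}$. Interior estimates give the bounds on the derivatives.
\end{proof}

\end{document}
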